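\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\cL{\mathcal{L}}
\newcommand\cK{\mathcal{K}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cS{\mathcal{S}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\tr}{tr}

\allowdisplaybreaks

\begin{document}

\title[Optimal turbulence for Calogero--Moser models]{The Optimal Rate of Turbulence for Continuum Calogero--Moser Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast Sobolev norms can grow in the focusing continuum Calogero--Moser model. Given $s>0$ and an unbounded nondecreasing function $\omega\geq1$, there is a global $H^\infty_+$ solution of mass $m$ with $\|u(t)\|_{H^s}\geq\omega(t)$ for all large $t$ if and only if $m>2\pi$ and $\int_1^\infty t^{-2}\log\omega(t)\,dt<\infty$. Along the way, we prove a spacetime bound for solutions of arbitrary mass and show that generic initial data lead to global solutions.
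\end{abstract}

\maketitle

\section{Introduction}

We study the focusing \emph{continuum Calogero--Moser model}
\begin{equation}\tag{CCM}\label{CCM}
    iu_t+u_{xx}-2iu\,\Pi\partial_x(|u|^2)=0
\end{equation}
on the line, where $\Pi$ is the projection onto positive frequencies. Except in Corollary~\ref{exotic}, solutions take values in $H^\infty_+=\bigcap_sH^s_+$, where $H^s_+=\Pi H^s(\R)$.

The equation was obtained in \cite{ABW} as a continuum limit of the Calogero--Moser particle system. G\'erard and Lenzmann \cite{GL} showed that it is completely integrable, with Lax operator
\[
    \cL_u=D-u\Pi\overline u,\qquad D=-i\partial_x .
\]
In particular, the norms $\|\cL_u^ku\|_{L^2}$ are conserved. The first two give the mass $M(u)=\|u\|_{L^2}^2$ and the energy $E(u)=\frac12\|\cL_uu\|_{L^2}^2$. These conservation laws control all Sobolev norms below the mass $2\pi$ of the soliton $Q(x)=\sqrt2/(x+i)$. On the other hand, the multisolitons of \cite{GL}, with masses $4\pi,6\pi,\dots$, grow like $|t|^{2s}$ in $H^s$.

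Hogan and Kowalski \cite{HK} proved that $2\pi$ is the threshold for such behaviour. For small $\varepsilon>0$ they found a solution of mass $2\pi+\varepsilon$ that either blows up in finite time or satisfies $\|u(t)\|_{H^s}\gtrsim t^s$. Their argument does not decide between these alternatives, nor does it say how far the lower bound can be raised. We give the optimal statement, at every mass.

\begin{theorem}[Optimal rate of turbulence]\label{main}
Let $m>0$ and $s>0$, and let $\omega:[0,\infty)\to[1,\infty)$ be nondecreasing and unbounded. There is a solution $u\in C([0,\infty);H^\infty_+)$ to \eqref{CCM} with $M(u)=m$ and
\[
    \|u(t)\|_{H^s}\geq\omega(t)\quad\text{for all sufficiently large $t$}
\]
if and only if $m>2\pi$ and
\begin{equation}\label{log}
    \int_1^\infty\frac{\log\omega(t)}{t^2}\,dt<\infty.
\end{equation}
When these conditions hold, $u$ may be chosen global in both time directions, with Schwartz initial data arbitrarily close to $\sqrt{m/2\pi}\,Q$ in $H^\infty_+$, and with $\|u(t)\|_{\dot H^\sigma}/\omega(|t|)\to\infty$ as $|t|\to\infty$ for every $\sigma>0$.
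\end{theorem}

Thus there are global solutions of mass $2\pi+\varepsilon$ that grow faster than $\exp(t/\log^2t)$, while no solution of any mass stays above $\exp(t/\log t)$. The theorem characterizes the lower bounds that a solution can obey. We do not claim that the norms of our solutions are comparable to $\omega$, and our upper bound is an average in time rather than a pointwise bound.

Let us review the developments since \cite{HK}. Kim, Kim, and Kwon \cite{KKK} constructed smooth solutions in the Hardy space that blow up in finite time, with mass arbitrarily close to $2\pi$. Outside the Hardy space, Jeong and Kim \cite{JK} obtained a discrete family of polynomial blowup rates. Soliton resolution was proved by Kim and Kwon \cite{KK}; see \cite{TZ} for a version in $L^2_+$ under additional hypotheses, and \cite{KLMV} for dispersive decay and scattering. On the circle, Chen and Lenzmann \cite{CL} classified blowup for finite-gap data, where all rates are polynomial, and constructed unstable examples.

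The closest work on rates is that of Jeong, Kim, Kim, and Kwon \cite{JKKK}. They showed that smooth single-bubble blowup has either a quantized polynomial rate or a superpolynomial one, and obtained a similar alternative for well-localized global solutions of mass below $4\pi$. They left open whether smooth superpolynomial blowup exists. Corollary~\ref{exotic} shows that it does. To our knowledge, neither superpolynomial growth nor an upper bound valid for all masses was previously known.

We will use the following results of G\'erard and Lenzmann.

\begin{proposition}[\cite{GL}]\label{known}\leavevmode
\begin{enumerate}
\item[(i)] Each $u_0\in H^\infty_+$ launches a unique maximal solution $u\in C((T_-,T_+);H^\infty_+)$, and $\|u(t)\|_{H^1}$ is unbounded near any finite endpoint. If $u^n_0\to u_0$ in $H^2$ and $J\subset(T_-,T_+)$ is a compact interval containing $0$, then $u^n$ exists on $J$ for large $n$ and $u^n\to u$ in $C(J;H^2)$.
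\item[(ii)] If $M(u_0)\leq2\pi$, then $u$ is global. If $M(u_0)<2\pi$, then $u$ is bounded in every $H^s$.
\item[(iii)] Up to phase, translation, and scaling, $Q$ is the only nonzero function in $H^1(\R)$ with zero energy. If $M(v_n)=2\pi$, $\|v_n\|_{\dot H^1}=1$, and $E(v_n)\to0$, then suitable translates of the $v_n$ have a subsequence that converges in $L^2$.
\end{enumerate}
\end{proposition}

\subsection{Overview of proof}
Section~\ref{s:density} deduces from the explicit formula of Killip, Laurens, and Vi\c{s}an \cite{KLV} that $|u(t)|^2\,dx$ is a spectral measure of $A_t=x+2t\cL_{u_0}$. Growth of Sobolev norms is equivalent to concentration of this measure.

In Section~\ref{s:upper} we bound the $\dot H^{-1/2}$ distance from $|u(t)|^2$ to $|u_0|^2$ on average in time, which yields the necessity of \eqref{log}. For periodic finite-gap potentials, the square of this distance is $-\log|F(t)|^2$, where $F$ is a determinant that is bounded and holomorphic in the lower half-plane. Subharmonicity then gives the bound, in the spirit of Herman's argument \cite{Herman}. Finite-gap potentials and their invariant subspaces are due to Badreddine \cite{Bad}, and the associated finite-dimensional contractions were used in \cite{CL}.

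In Section~\ref{s:generic} we show by transversality that, for generic data, no $A_t$ has an eigenvalue. Such data lead to global solutions. Finally, in Section~\ref{s:growth} we start, as in \cite{HK}, from a negative eigenvalue of $\cL_{u_0}$. We turn it into an approximate eigenvector of $A_t$ whose error is governed by the size of $u_0$ at distance $\sim|t|$ from the origin. Functions in the Hardy space can decay at any rate allowed by \eqref{log}, and this completes the proof.

\subsection{Notation}
The Fourier transform is unitary and $\langle f,g\rangle=\int f\overline g$. Unlabelled norms are $L^2$ norms or operator norms. We write $L^2_+=H^0_+$ and $\cS_+=\cS(\R)\cap L^2_+$. Functions in $L^2_+$ are identified with their holomorphic extensions, which obey $|f(z)|\lesssim(\Im z)^{-1/2}\|f\|$.

We let $\cL_u$ act on all of $L^2(\R)$. It is reduced by $L^2_+$, where its essential spectrum is $[0,\infty)$, and it equals $D$ on the orthogonal complement. The \emph{time reversal} $u(t,x)\mapsto\overline{u(-t,-x)}$ preserves \eqref{CCM}, the Hardy space, and the spectrum of $\cL_u$ on $L^2_+$.

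\section{The mass density}\label{s:density}

For $u_0\in H^1_+$ and $t\in\R$, the operator
\[
    A_t:=x+2t\cL_{u_0}=e^{itD^2}xe^{-itD^2}-2t\,u_0\Pi\overline{u_0}
\]
is self-adjoint on $L^2(\R)$, with core $\cS(\R)$. The unitary $e^{-i\xi A_t}$ is strongly continuous in $t$ and norm continuous in $u_0$. Let $\mu_t$ be the spectral measure of $A_t$ associated with the vector $u_0$.

\begin{proposition}\label{density}
If $u_0\in H^\infty_+$, then $\mu_t=|u(t,x)|^2\,dx$ for all $t\in(T_-,T_+)$.
\end{proposition}

This is a variant of the explicit formula of \cite{KLV}, which states the following. If $u_0\in H^\infty_+$, $xu_0\in L^2$, $t\in(T_-,T_+)$, and $\Im z>0$, then
\begin{equation}\label{explicit}
    u(t,z)=\tfrac1{i\sqrt{2\pi}}\widehat F(0+),\qtq{where}F=(X+2t\cL_{u_0}-z)^{-1}u_0\in L^2_+ .
\end{equation}
Here $X$ acts on Fourier transforms as $i\frac d{d\xi}$ on $(0,\infty)$, with no boundary condition.

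\begin{proof}[Proof of Proposition~\ref{density}]
By Proposition~\ref{known}(i) and density, we may assume that $u_0\in\cS_+$. Let $G=(A_t-z)^{-1}u_0$. Then $\widehat G\in H^1_{\mathrm{loc}}$, and restricting the equation for $\widehat G$ to $\xi>0$ shows that $\Pi G=F$. On $\xi<0$ this equation reads $i\widehat G'+(2t\xi-z)\widehat G=0$, so $|\widehat G(\xi)|=|\widehat G(0)|e^{\xi\Im z}$ there. Hence
\[
    \frac1\pi\int\frac{\Im z}{|x-z|^2}\,d\mu_t(x)=\frac{\Im z}\pi\|G\|^2\geq\frac{|\widehat G(0)|^2}{2\pi}=|u(t,z)|^2 .
\]
Sending $\Im z\to0$ gives $\mu_t\geq|u(t)|^2\,dx$. Both measures have total mass $M(u_0)$.
\end{proof}

Next we relate Sobolev norms to concentration of mass.

\begin{lemma}\label{conc}
There is an absolute constant $\eta>0$ such that the following hold for every $H^\infty_+$ solution. The implicit constants depend on $u_0$, $k$, and $s$.
\begin{enumerate}
\item[(i)] If $\int_I|u(t)|^2\leq\eta$ for all intervals $I$ of length $r\leq1$, then $\|u(t)\|_{H^1}\lesssim r^{-1}$.
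\item[(ii)] For each $k$ there is $C_k$ such that $\|u(t)\|_{H^k}\lesssim(1+\|u(t)\|_{H^1})^{C_k}$.
\item[(iii)] If $\int_I|u(t)|^2\geq\pi$ for some interval $I$, then $\|u(t)\|_{\dot H^s}\gtrsim|I|^{-s}$ for $s>0$.
\end{enumerate}
Part \emph{(iii)} holds for any $H^s$ function, with a constant depending only on $s$ and the mass.
\end{lemma}

\begin{proof}
Summing the Gagliardo--Nirenberg inequality over intervals of length $r$ gives $\|u\|_{L^6}^3\lesssim\eta(\|u_x\|+r^{-1}\|u\|)$. Since $\|u_x\|\leq\|\cL_uu\|+C\|u\|_{L^6}^3$, part (i) follows when $\eta$ is small.

The functions $f_j=\cL_u^ju$ are bounded in $L^2$ and satisfy $Df_j=f_{j+1}+u\Pi(\overline uf_j)$. Thus
\[
    \|Df_j\|_{H^k}\lesssim\|f_{j+1}\|_{H^k}+\|u\|_{H^{\max(k,1)}}^2\|f_j\|_{H^k}.
\]
By induction on $k$, every $\|f_j\|_{H^k}$ is bounded by a power of $1+\|u\|_{H^1}$. This gives (ii).

For (iii), splitting at frequency $N$ gives $\sqrt\pi\leq(|I|NM(u))^{1/2}+N^{-s}\|u\|_{\dot H^s}$. Take $N=(|I|M(u))^{-1}$.
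\end{proof}

The following criterion is an analogue on the line of the one used in \cite{CL}.

\begin{corollary}\label{criterion}
If $T\in\{T_-,T_+\}$ is finite, then $A_T$ has an eigenvalue.
\end{corollary}

\begin{proof}
By Lemma~\ref{conc}(i), there are times $t_n\to T$ and intervals with $|I_n|\to0$ and $\mu_{t_n}(I_n)\geq\eta$. The Fourier transforms of $\mu_{t_n}$ converge pointwise to that of $\mu_T$, so these measures are tight and converge weakly. Therefore $\mu_T$ has an atom.
\end{proof}

\section{An upper bound for all solutions}\label{s:upper}

The goal of this section is the following estimate, which requires neither smallness nor spatial decay.

\begin{theorem}[Spacetime bound]\label{upper}
Every $H^\infty_+$ solution to \eqref{CCM} satisfies
\begin{equation}\label{spacetime}
    \int_{T_-}^{T_+}\big\||u(t)|^2-|u_0|^2\big\|_{\dot H^{-1/2}}^2\,\frac{dt}{t^2}\lesssim\big(1+M(u_0)^2\big)\|u_0\|_{\dot H^1}^2
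\end{equation}
with an absolute implicit constant. Moreover, for every $s\geq0$,
\begin{equation}\label{logbound}
    \int_{T_-}^{T_+}\frac{\log(1+\|u(t)\|_{H^s})}{1+t^2}\,dt<\infty .
\end{equation}
\end{theorem}

We first work on the unit circle $\T$ with normalized measure. Here $\cH$ is the Hardy space, $\Pi$ is the projection onto it, $S$ is multiplication by $z$, and $D=z\partial_z$.

\begin{lemma}\label{matrix}
Let $\theta$ be a Blaschke product of finite degree $N$, let $V=\cH\ominus\theta\cH$, and let $Z=S^*|_V$. Let $\Lambda$ be self-adjoint on $V$, with eigenvalues $0\leq a_0\leq\dots\leq a_{N-1}$, and put $\Sigma_t=e^{-2it\Lambda}Z$. Then
\begin{equation}\label{matrix bound}
    \int_\R\sum_{k\geq1}\frac{|\tr\Sigma_t^k-\tr\Sigma_0^k|^2}k\,\frac{dt}{t^2}\leq4\pi\Big[\sum_{k\geq1}\tr(Z^{*k}\Lambda Z^k)-\sum_{j=0}^{N-1}(N-1-j)a_j\Big].
\end{equation}
\end{lemma}

\begin{proof}
For $\Im t\leq0$, define $U_t:V\to\cH$ by $U_tf=\sum_{n\geq0}(\Sigma_t^nf)(0)z^n$. This is a contraction because $\|f\|^2\geq|f(0)|^2+\|\Sigma_tf\|^2$, with equality for real $t$. Let $P_V$ be the orthogonal projection onto $V$ and set
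\[
    F(t)=\det(P_VU_t).
\]
Elements of $V$ have exponentially decaying Taylor coefficients, so $F$ is holomorphic near the closed lower half-plane. As $U_0$ is the inclusion, $F(0)=1$. Differentiating the identity
\begin{equation}\label{recursion}
    U_tf=f(0)+SU_te^{-2it\Lambda}Zf
\end{equation}
gives $\partial_tU_t|_{t=0}=-2i\sum_{k\geq1}S^k\Lambda Z^k$. Hence $F'(0)=-2i\sum_{k\geq1}\tr(Z^{*k}\Lambda Z^k)$.

Let $\pi_n(B)=\|\bigwedge^nB\|$ be the product of the $n$ largest singular values of $B$. The map $f\mapsto(f(0),Zf)$ is an isometry, so \eqref{recursion} gives
\[
    \pi_n(U_t)\leq\pi_n(1\oplus U_te^{-2it\Lambda})\leq\pi_{n-1}(U_t)\,e^{-2|\Im t|(a_0+\dots+a_{n-2})}.
\]
Iterating, we find $|F(t)|\leq e^{-2\sigma|\Im t|}$ with $\sigma=\sum_j(N-1-j)a_j$. Thus $G(t)=e^{2i\sigma t}F(t)$ is bounded by $1$ in the lower half-plane. By subharmonicity,
\[
    \frac1\pi\int_\R\frac{-\log|F(t)|}{t^2+y^2}\,dt\leq-\frac{\log|G(-iy)|}y\qtq{for}y>0.
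\]
As $y\to0$, the right side tends to $\Re(iG'(0))$. So $\int-\log|F(t)|^2\,t^{-2}\,dt$ is at most the right side of \eqref{matrix bound}.

It remains to compute $|F(t)|$ for real $t$. We may discard the discrete set where $F(t)=0$. An eigenvector of $\Sigma_t$ with unimodular eigenvalue lies in $\ker U_t$, so the eigenvalues $w_j$ of $\Sigma_t$ lie in the open disk. Hence $U_t$ is an isometry. By Cramer's rule its range is $\{p/\prod_j(1-w_jz):\deg p<N\}$, and $V$ is the corresponding space for the eigenvalues $w_j'$ of $\Sigma_0$. Using the bases $(1-w_jz)^{-1}$ and $(1-w_j'z)^{-1}$ and Cauchy's determinant formula, we obtain
\[
    |F(t)|^2=\prod_{j,l}\frac{(1-w_j\overline{w_l})(1-w'_j\overline{w'_l})}{|1-w_j\overline{w'_l}|^2}=\exp\Big(-\sum_{k\geq1}\frac{|\tr\Sigma_t^k-\tr\Sigma_0^k|^2}k\Big).
\]
The case of repeated eigenvalues follows by continuity.
\end{proof}

When $\Lambda$ is a Lax operator, the two terms on the right of \eqref{matrix bound} have size $N^3$. Their difference, however, is bounded independently of $N$.

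\begin{proposition}\label{periodic}
Let $v$ be a polynomial with $v(0)=0$. On $\cH$, put $L=D-v\Pi\overline v$, and let
\[
    m=\|v\|^2,\qquad\kappa=\|v\|_{L^\infty}^2,\qquad\tau_k(t)=\big\langle(e^{-2it(L+\kappa)}S^*)^kv,v\big\rangle .
\]
Then
\begin{equation}\label{periodic bound}
    \int_\R\sum_{k\geq1}\frac{|\tau_k(t)-\tau_k(0)|^2}k\,\frac{dt}{t^2}\lesssim\|Dv\|^2+m\kappa^2+(1+m)^3 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Finite-gap potentials.} We first prove \eqref{periodic bound} for rational $v$ such that, for some finite Blaschke product $\theta$ and some $c\in\R$,
\begin{equation}\label{gap}
    v\in V=\cH\ominus\theta\cH,\qquad v(0)=\theta(0)=0,\qquad D\theta/\theta=c+|v|^2\ \text{ on }\T .
\end{equation}
Write $\rho=|v|^2$, and note that $\theta$ has degree $N=c+m$. Since $\overline v\theta\in\cH$, we have $L(\theta f)=\theta(D+c)f$. Thus $V$ reduces $L$. All traces below are taken over $V$.

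A direct computation gives
\begin{equation}\label{commutation}
    (L+1)S^*=S^*(L+vv^*),\qtq{where}vv^*=\langle\,\cdot\,,v\rangle v .
\end{equation}
Take $\Lambda=(L+\kappa)|_V\geq0$ in Lemma~\ref{matrix}. Then $(L+1)\Sigma_t=\Sigma_t(L+vv^*)$. Multiplying by $\Sigma_t^{k-1}$ and taking traces shows that $\tr\Sigma_t^k=\tau_k(t)$. It therefore suffices to bound the bracket in \eqref{matrix bound}.

We begin with its second term. The operator $Z$ maps $V\ominus\C1$ unitarily onto $V\ominus\C S^*\theta$. Moreover, $(L+vv^*)1=0$ and $(L+1)S^*\theta=cS^*\theta$. So \eqref{commutation} yields $\tr(L+1)^p-c^p=\tr(L+vv^*)^p$ for $p\geq1$. With $I_1=\langle Lv,v\rangle$ and $I_2=\|Lv\|^2$, the cases $p=2,3$ read
\[
    \tr L=\tbinom c2+\tbinom m2+I_1,\qquad\tr L^2+\tr L=\tfrac13(c^3-c+m^3-m)+I_2+mI_1 .
\]
Let $\lambda_0\leq\dots\leq\lambda_{N-1}$ be the eigenvalues of $L|_V$, and let $b_j=j-m$. Then $N-1-j=c-1-b_j$ and $\sum b_j^2=\beta(c)-\beta(-m)$, where $\beta(x)=\frac{x^3}3-\frac{x^2}2+\frac x6$. Using $2b_j\lambda_j\leq b_j^2+\lambda_j^2$, we find
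\begin{equation}\label{second}
\begin{aligned}
    \sum_j(N-1-j)\lambda_j&\geq(c-1)\tr L-\tfrac12\tr L^2-\tfrac12\sum_jb_j^2\\
    &=\tbinom c3+c\big[\tbinom m2+I_1\big]-\tfrac12I_2-\tfrac12(1+m)I_1+O\big((1+m)^3\big).
\end{aligned}
\end{equation}

For the first term of the bracket, we use
\[
    \sum_{k\geq1}S^kS^{*k}=D\qtq{and}\sum_{k\geq1}S^kLS^{*k}=\tbinom D2-vD\Pi\overline v .
\]
We have $\|P_Vz^n\|^2=\sum_{l>n}|\widehat\theta(l)|^2$ and $\|P_Vz^nv\|^2=\sum_{l>n}|\widehat{\theta\overline v}(l)|^2$. Summing over $n$ and using $D\theta=(c+\rho)\theta$ gives
\begin{gather*}
    \tr D=\big\langle\tbinom D2\theta,\theta\big\rangle=\int\tbinom{c+\rho}2,\qquad
    \tr\tbinom D2=\big\langle\tbinom D3\theta,\theta\big\rangle=\int\tbinom{c+\rho}3,\\
    \tr(vD\Pi\overline v)=\big\langle\tbinom D2\theta\overline v,\theta\overline v\big\rangle
    =\tbinom c2m+(c-\tfrac12)J+\tfrac12\|(D-\rho)v\|^2,
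\end{gather*}
where $J=\int\rho^2-\langle Dv,v\rangle$. Since $\binom{c+\rho}3=\binom c3+\binom c2\rho+c\binom\rho2+\binom\rho3$, it follows that
\begin{equation}\label{first}
    \sum_{k\geq1}\tr(Z^{*k}LZ^k)\leq\tbinom c3+c\Big[\int\tbinom\rho2-J\Big]+\int\tbinom\rho3+\tfrac12J .
\end{equation}

Now $I_1=\langle Dv,v\rangle-\frac12\int\rho^2-\frac12m^2$, so the coefficients of $c$ in \eqref{second} and \eqref{first} agree. Replacing $L$ by $L+\kappa$ adds $\kappa[\tr D-\binom N2]=\frac\kappa2(\int\rho^2-m^2)$ to their difference. The bracket in \eqref{matrix bound} is therefore at most
\[
    \int\tbinom\rho3+\tfrac12J+\tfrac12I_2+\tfrac12(1+m)I_1+\tfrac\kappa2\int\rho^2+O\big((1+m)^3\big).
\]
This is bounded by a constant multiple of the right side of \eqref{periodic bound}.

\emph{Step 2: Approximation.} By Fatou's lemma, it suffices to approximate a polynomial $v$ in $C^1(\T)$ by functions satisfying \eqref{gap}. After a small dilation, we may assume that $v$ has no zeros on $\T$. Write $f^*(z)=\overline{f(1/\overline z)}$ and $\rho=|v|^2$. Let $q_n$ be the $n$th Taylor polynomial of the zero-free entire function $\exp(-\sum_{k\geq1}\widehat\rho(k)z^k/k)$. Then
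\[
    \rho_n:=m-Dq_n/q_n-(Dq_n/q_n)^*\longrightarrow vv^*\quad\text{locally uniformly on }\C\setminus\{0\}.
\]
For large $n$, the polynomial $q_n$ has no zeros in the closed disk and $\rho_n>0$ on $\T$. By the Fej\'er--Riesz theorem, $\rho_nq_nq_n^*=p_np_n^*$, where $p_n$ has degree at most $n$, has no zeros in the closed disk, and satisfies $p_n(0)>0$. The outer functions $p_n/q_n$ have modulus $\sqrt{\rho_n}$ on $\T$, so they converge in $C^\infty(\T)$ to the outer factor of $v$.

Let the inner factor of $v$ be $\gamma z^d\prod_j\frac{z-\alpha_j}{1-\overline{\alpha_j}z}$, with $\alpha_j\neq0$. By Hurwitz's theorem, $\rho_n$ has zeros $\alpha_{j,n}\to\alpha_j$, counted with multiplicity. Hence $\prod_j(1-\overline{\alpha_{j,n}}z)$ divides $p_n$. Put
\[
    v_n=\gamma z^d\,\frac{p_n}{q_n}\prod_j\frac{z-\alpha_{j,n}}{1-\overline{\alpha_{j,n}}z},\qquad N=n+d+1,\qquad\theta_n=z^N\frac{q_n^*}{q_n}.
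\]
Then $v_n\to v$ in $C^\infty(\T)$. Since $q_nv_n$ is a polynomial of degree less than $N$, we have $v_n\perp\theta_n\cH$. Finally, $D\theta_n/\theta_n=N-m+|v_n|^2$ on $\T$. Thus $v_n$ satisfies \eqref{gap}.
\end{proof}

We now let the period tend to infinity. Only the operators need to converge, so no periodic solutions are involved.

\begin{proof}[Proof of Theorem~\ref{upper}]
By Proposition~\ref{known}(i) and Fatou's lemma, it suffices to prove \eqref{spacetime} when $\widehat{u_0}\in C_c^\infty(0,\infty)$. For $h>0$, apply Proposition~\ref{periodic} to
\[
    v_h=\sqrt{h/2\pi}\,\sum_n\widehat{u_0}(nh)z^n ,
\]
and write $L_h$, $\kappa_h$, $\tau^h_k$ for the associated objects. By Poisson summation, $h\kappa_h\to\kappa:=\|u_0\|_{L^\infty}^2$ as $h\to0$. Also $2\pi\|v_h\|^2\to M(u_0)$ and $2\pi h^2\|Dv_h\|^2\to\|u_0\|_{\dot H^1}^2$.

Let $\iota:\cH\to L^2_+$ be the isometry for which $\widehat{\iota f}=h^{-1/2}\widehat f(n)$ on $[nh,(n+1)h)$. Then $\iota S^*=\Pi e^{-ihx}\iota$ and $\iota v_h\to u_0/\sqrt{2\pi}$. In Fourier variables, $u_0\Pi\overline{u_0}$ has the kernel
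\[
    \frac1{2\pi}\int_0^\infty\widehat{u_0}(\xi-\zeta)\overline{\widehat{u_0}(\xi'-\zeta)}\,d\zeta .
\]
Define $\cL_h$ on $L^2(\R)$ from $\cL_{u_0}$ by rounding $\xi$ and $\xi'$ down to $h\mathbb Z$, both in this kernel and in the symbol of $D$, and by replacing the integral with its Riemann sum over $\zeta\in\{0,h,2h,\dots\}$. Then $\cL_h\iota=h\,\iota L_h$. Schur's test gives $\|\cL_h-\cL_{u_0}\|\lesssim h$.

The negative frequencies form an invariant subspace for both $e^{-ihx}$ and $\cL_h$, so
\[
    \tau^h_k(h^2t)=e^{-2ih^2\kappa_hkt}\big\langle(e^{-2iht\cL_h}e^{-ihx})^k\iota v_h,\iota v_h\big\rangle .
\]
Fix $\xi>0$ and take $k=\lceil\xi/h\rceil$. Replacing $\cL_h$ by $\cL_{u_0}$ costs $O(h)$. By Trotter's product formula, which holds locally uniformly in $\xi$, the right side converges to $\frac1{2\pi}e^{-2i\kappa t\xi}\langle e^{-i\xi A_t}u_0,u_0\rangle$.

Put $\rho(t)=|u(t)|^2$. Multiplying \eqref{periodic bound} by $h^2$ and using Fatou's lemma and Proposition~\ref{density}, we obtain
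\[
    \int_{T_-}^{T_+}\!\!\int_0^\infty\big|e^{-2i\kappa t\xi}\widehat\rho(t,\xi)-\widehat\rho(0,\xi)\big|^2\,\frac{d\xi}\xi\,\frac{dt}{t^2}\lesssim\|u_0\|_{\dot H^1}^2+M(u_0)\kappa^2 .
\]
The phase may be removed, because
\[
    \int_\R\int_0^\infty|e^{-2i\kappa t\xi}-1|^2|\widehat\rho(0,\xi)|^2\,\frac{d\xi}\xi\,\frac{dt}{t^2}\lesssim\kappa\|\rho(0)\|^2\leq M(u_0)\kappa^2 .
\]
As $\kappa^2\leq M(u_0)\|u_0\|_{\dot H^1}^2$, this proves \eqref{spacetime}.

The convolution kernel of $(1+D^2)^{-1/2}$ is positive, and is $\gtrsim\log(1/|x|)$ for $|x|\leq1$. For any interval with $|I|\leq1$, we therefore have
\[
    \Big(\int_I\rho\Big)^2\log\frac1{|I|}\lesssim\|\rho\|_{H^{-1/2}}^2 .
\]
So Lemma~\ref{conc}(i) applies with $r=\exp(-C\|\rho(t)\|_{H^{-1/2}}^2)$. Combined with Lemma~\ref{conc}(ii), this gives
\[
    \log(1+\|u(t)\|_{H^s})\lesssim1+\|\rho(t)-\rho(0)\|_{\dot H^{-1/2}}^2 ,
\]
with a constant depending on $u_0$ and $s$. Thus \eqref{logbound} follows from \eqref{spacetime}.
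\end{proof}

\section{Generic global existence}\label{s:generic}

In this section we show that finite-time blowup is exceptional at every mass.

\begin{theorem}[Generic global existence]\label{generic}
Let $Y$ be a separable complex Hilbert space that is continuously embedded in $\cS_+$ and dense in $L^2_+$. For each $m>0$, the data leading to global solutions form a residual subset of $Y_m=\{u\in Y:M(u)=m\}$.
\end{theorem}

Throughout this section, $u\in\cS_+$ denotes the initial data. For $\alpha,\lambda\in\R$, let
\[
    \phi(x)=\alpha x^2-\lambda x\qtq{and}B=\cL_u+\phi',
\]
so that $A_t-2t\lambda=2tB$ when $\alpha=1/(4t)$. We have $[x,\Pi]h=\frac i{2\pi}\int h$, and hence $[x,B]f=if-\frac i{2\pi}\langle f,u\rangle u$. This gives the identity
\begin{equation}\label{virial}
    \|f\|^2-\tfrac1{2\pi}|\langle f,u\rangle|^2=2\Im\langle Bf,xf\rangle\qtq{for}f\in H^1\text{ with }xf\in L^2 .
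\end{equation}
For eigenfunctions of $\cL_u$, it goes back to \cite{GL}.

As in the construction of Jost solutions \cite{FR}, we pass to an integral equation. Define a right inverse of $D+\phi'$ by
\[
    \cG h(x)=i\int_{-\infty}^xe^{i\phi(y)-i\phi(x)}h(y)\,dy,
\]
and for $g\in L^2_+$ put
\[
    \cK g=\Pi\big(\overline u\,\cG(ug)\big),\qquad j(g)=\int e^{i\phi}ug\,dx .
\]
The operator $\cK$ is Hilbert--Schmidt on $L^2_+$. Both $\cK$ and $j$ depend smoothly on $(\alpha,\lambda,u)\in\R^2\times Y$. Comparing the kernels of $\cG$ and $\cG^*$ gives
\begin{equation}\label{imK}
    \cK-\cK^*=i\,j^*j .
\end{equation}

\begin{lemma}\label{simple}
If $\ker B\neq0$, then $1$ is an eigenvalue of $\cK$. If $\cK g=g\neq0$, then this eigenvalue is algebraically simple, $j(g)=0$, and $\cK^*g=g$. Moreover, $f=\cG(ug)=\cG^*(ug)$ is rapidly decaying and satisfies $g=\Pi(\overline uf)$ and $\langle f,u\rangle\neq0$.
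\end{lemma}

\begin{proof}
If $Bf=0$ with $0\neq f\in L^2$, put $g=\Pi(\overline uf)$. Then $(e^{i\phi}f)'=ie^{i\phi}ug$, so $f=\cG(ug)$ and $\cK g=g\neq0$.

Conversely, if $\cK g=g\neq0$, then \eqref{imK} gives $j(g)=0$ and $\cK^*g=g$. Hence $f=\cG(ug)=\cG^*(ug)$ decays rapidly at both ends, $g=\Pi(\overline uf)$, and $Bf=0$. By \eqref{virial}, $\langle f,u\rangle\neq0$. Thus the linear functional $g\mapsto\langle f,u\rangle$ is injective on $\ker(1-\cK)$, and this space is one-dimensional. There is no Jordan block, since $g$ is orthogonal to the range of $1-\cK$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}]
The hypotheses on $Y$ are preserved by time reversal, so it suffices to show that $T_-=-\infty$ on a residual set. By Corollary~\ref{criterion} and Lemma~\ref{simple}, it is enough to prove that
\[
    \mathcal Z=\{(\alpha,\lambda,u)\in(-\infty,0)\times\R\times Y_m:1\text{ is an eigenvalue of }\cK\}
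\]
has meagre projection onto $Y_m$. We will show that $\mathcal Z$ is a submanifold of codimension three. The projection $\mathcal Z\to Y_m$ is then a smooth Fredholm map of index $-1$, and its image is meagre by the Sard--Smale theorem \cite{Smale}.

Fix a point of $\mathcal Z$. Near it, the simple eigenvalue $1$ continues to a smooth eigenvalue $\nu$ of $\cK$, with a smooth unit eigenvector $g$. By \eqref{imK}, $\Im\nu=\frac12|j(g)|^2$. So $\mathcal Z$ is locally the zero set in $\R^2\times Y$ of
\[
    \Phi=\big(M(u)-m,\ \Re\nu-1,\ j(g)\big)\in\R\times\R\times\C .
\]
We must show that $d\Phi$ is onto at the chosen point.

Let $f$ be as in Lemma~\ref{simple}. Since $\cK^*g=g$, the first variation of $\nu$ is $\dot\nu=\langle\dot\cK g,g\rangle$. From $\partial_\lambda\cG=i[x,\cG]$ and $ug=(D+\phi')f$, we get
\[
    \partial_\lambda\nu=i\langle xf,ug\rangle-i\langle xug,f\rangle=\|f\|^2>0 .
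\]
Also, the derivative of $M$ in the direction $u$ is $2m$. It thus remains to show that the range of $d\Phi$ contains $\{0\}\times\{0\}\times\C$.

As $j(g)=0$, the vector $j^*1$ is orthogonal to $g$. We may therefore solve $(1-\cK^*)g^\flat=j^*1$ with $g^\flat\perp g$. Now vary $u$ in a direction $w$. From $(1-\cK)\dot g=\dot\cK g-\dot\nu g$ we find $j(\dot g)=\langle\dot\cK g,g^\flat\rangle$. Consequently,
\begin{equation}\label{dPhi}
    d\Phi(w)=\Big(2\Re\langle w,u\rangle,\ \ 2\Re\langle wg,f\rangle,\ \ \langle wg,e\rangle+\langle f,wg^\flat\rangle\Big),
\end{equation}
where $e=e^{-i\phi}+\cG^*(ug^\flat)$. The function $e$ is bounded, and $e^{i\phi}e-1$ decays rapidly as $x\to+\infty$. Thus \eqref{dPhi} is continuous in $w\in L^2_+$. Since $Y$ is dense and the target is finite-dimensional, allowing all $w\in L^2_+$ does not change the range.

Fix a nonzero $0\leq\chi\in C_c^\infty(1,2)$ and let $w_R=R^{-1/2}\chi(x/R)e^{-i\phi}$. Because $\alpha<0$, we have $-\phi'\sim R$ on the support of $w_R$ when $R$ is large. One integration by parts gives $|\widehat{w_R}(\xi)|\lesssim R^{-1/2}(R+|\xi|)^{-1}$ for $\xi\leq0$, so $\|w_R-\Pi w_R\|\lesssim R^{-1}$. Next, the formula for $[x,\Pi]$ gives
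\[
    xg=\tfrac i{2\pi}\langle f,u\rangle+\Pi(x\overline uf),
\]
and the last term belongs to $L^2$. As $u$ and $f$ decay rapidly, we conclude that for each $\zeta\in\C$,
\[
    d\Phi\big(\zeta R^{1/2}\Pi w_R\big)=\Big(0,\ 0,\ \tfrac{i\zeta}{2\pi}\langle f,u\rangle\int\chi(x)\,\tfrac{dx}x\Big)+O(R^{-1/2}).
\]
Since $\langle f,u\rangle\neq0$ and the range of $d\Phi$ is closed, sending $R\to\infty$ finishes the proof.
\end{proof}

\section{Growth of Sobolev norms}\label{s:growth}

We now construct the solutions in Theorem~\ref{main}. They can be found near any initial data whose Lax operator has a negative eigenvalue.

\begin{theorem}[Fast turbulence]\label{fast}
Let $\omega\geq1$ be nondecreasing and satisfy \eqref{log}. Suppose that $w\in H^\infty_+$ and that $\cL_w$ has a negative eigenvalue. Then every neighbourhood of $w$ in $H^\infty_+$ contains some $u_0\in\cS_+$ with $M(u_0)=M(w)$ whose solution is global and satisfies
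\[
    \lim_{|t|\to\infty}\frac{\|u(t)\|_{\dot H^s}}{\omega(|t|)}=\infty\qtq{for every}s>0 .
\]
\end{theorem}

The main step converts spatial decay of the data into concentration of the solution.

\begin{proposition}\label{quasimode}
Let $u_0\in\cS_+$, and suppose that the lowest eigenvalue $\lambda_0$ of $\cL_{u_0}$ is negative. Put
\[
    \delta(R)=\sup\{(1+|z|)|u_0(z)|:\Im z\geq0,\ |z|\geq R\}.
\]
For all sufficiently large $|t|$, there is an interval $I_t$ such that
\[
    \mu_t(I_t)\geq\pi\qtq{and}|I_t|\lesssim|t|\,\delta(|\lambda_0t|/2).
\]
The implicit constant depends on $u_0$.
\end{proposition}

\begin{proof}
By time reversal we may take $t>0$. We use the notation of Section~\ref{s:generic}, with $u=u_0$, $\alpha=1/(4t)$, and $\lambda\in[2\lambda_0,\lambda_0/2]$. Write $x_0=2t\lambda$ and $\delta=\delta(|\lambda_0|t/2)$. Note that $\delta\to0$ as $t\to\infty$.

We first show that $\|j\|\lesssim\delta$. Up to a real constant, $\phi(z)=(z-x_0)^2/(4t)$. So for $g\in\cS_+$ we may rotate the half-line $[x_0,\infty)$ in the integral $j(g)$ to the ray $z=x_0+e^{i\pi/4}r$, $r\geq0$. On the resulting contour, $|e^{i\phi}|\leq1$ and $|z|\geq|\lambda_0|t/2$. On the ray, $|z|\gtrsim r$ and $|g(z)|\lesssim r^{-1/2}\|g\|$. Therefore
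\[
    |j(g)|\lesssim\delta\int_{-\infty}^{x_0}\frac{|g(x)|}{1+|x|}\,dx+\delta\|g\|\int_0^\infty\frac{dr}{(1+r)\sqrt r}\lesssim\delta\|g\| .
\]

At $\alpha=0$, the operator $\cK$ equals $\Pi\overline u(D-\lambda)^{-1}u$ on $L^2_+$. By the Birman--Schwinger principle, its largest eigenvalue is less than $1$ at $\lambda=2\lambda_0$ and greater than $1$ at $\lambda=\lambda_0/2$. By continuity, the same is true of $\frac12(\cK+\cK^*)$ when $t$ is large. Hence for some $\lambda$ in our interval, $\frac12(\cK+\cK^*)$ has a unit eigenvector $g$ with eigenvalue $1$. By \eqref{imK}, $\|\cK g-g\|\lesssim\delta^2$.

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$, and set
\[
    f=\cG(ug)-i\,j(g)\chi e^{-i\phi}.
\]
Then $f$ is bounded, and $|f(x)|\leq\int_{|y|\geq|x|}|ug|$ for $|x|\geq1$. So $\|f\|+\|xf\|\lesssim1$ uniformly in $t$. Moreover,
\[
    \|\Pi(\overline uf)-g\|\lesssim\delta\qtq{and}(D+\phi')f=ug-j(g)\chi'e^{-i\phi}.
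\]
Thus $f\in H^1$, $\|f\|\gtrsim1$, and $\|Bf\|\lesssim\delta$. After normalizing $f$ in $L^2$ and using \eqref{virial}, we have
\[
    \|(A_t-x_0)f\|\lesssim t\delta\qtq{and}|\langle f,u\rangle|^2=2\pi+O(\delta).
\]
Let $I_t=[x_0-Kt\delta,x_0+Kt\delta]$. The spectral theorem gives $|\langle f,u\rangle|\leq\mu_t(I_t)^{1/2}+O(K^{-1})$, and the claim follows for large $K$.
\end{proof}

Next we need a large supply of rapidly decaying data. We use an infinite product of the kind introduced by Ingham \cite{Ingham}.

\begin{lemma}\label{data}
Let $\omega\geq1$ be nondecreasing and satisfy \eqref{log}, and let $C>0$. There is a separable Hilbert space $Y$, continuously embedded in $\cS_+$ and dense in $H^\infty_+$, such that each $u\in Y$ obeys
\begin{equation}\label{decay}
    |u(z)|\lesssim_{u,p}\big(|z|\,\omega(C|z|)\big)^{-p}\qtq{for all}p>0,\ \Im z\geq0,\ |z|\geq1 .
\end{equation}
\end{lemma}

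\begin{proof}
For $l\geq0$, let $\Omega_l=\log(2^{l+1}\omega(2^{l+1}C))$. By \eqref{log}, $\sum2^{-l}\Omega_l<\infty$. Choose positive integers $n_l$ with $n_l/\Omega_l\to\infty$ and $\sum2^{-l}n_l<\infty$, and put
\[
    W_k(z)=\prod_{l\geq k}(1-2^{-l}iz)^{-n_l}.
\]
For $\Im z\geq0$, every factor has modulus at most $1$. If also $2^l\leq|z|<2^{l+1}$, the $l$th factor has modulus at most $2^{-n_l/2}$. Thus $W_0$ satisfies \eqref{decay}. On $\R$, the function $W_k'/W_k$ and each of its derivatives are $O(\sum_{l\geq k}2^{-l}n_l)$. It follows that $W_0\in\cS_+$, and that $W_kb\to b$ in $H^\infty_+$ for every $b\in\cS_+$.

Let $Y=\{W_0b:b\in L^2_+,\ e^\xi\widehat b\in L^2\}$, with norm $\|e^\xi\widehat b\|$. Such functions $b$ and all their derivatives are bounded on the closed upper half-plane. This gives the embedding and \eqref{decay}. If $\widehat b\in C_c^\infty(0,\infty)$, then $W_kb\in Y$, because $W_k/W_0$ is a polynomial. Hence $Y$ is dense in $H^\infty_+$.
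\end{proof}

In particular, Theorem~\ref{generic} shows that data with global solutions are dense in $H^\infty_+$. By Proposition~\ref{known}(i), they form a residual subset of that space.

\begin{proof}[Proof of Theorem~\ref{fast}]
Let $\lambda_w<0$ be the lowest eigenvalue of $\cL_w$, and let $m=M(w)$. Take $Y$ from Lemma~\ref{data} with $C=4/|\lambda_w|$. The bottom of the spectrum of $\cL_u$ on $L^2_+$ depends continuously on $u\in H^1_+$. So the elements of $Y_m$ that lie in a given open neighbourhood of $w$ and have lowest eigenvalue $\lambda_0<\lambda_w/2$ form a nonempty open subset of $Y_m$. By Theorem~\ref{generic}, one of them launches a global solution $u$.

Propositions~\ref{density} and~\ref{quasimode}, together with \eqref{decay}, provide intervals $I_t$ such that
\begin{equation}\label{intervals}
    \int_{I_t}|u(t,x)|^2\,dx\geq\pi\qtq{and}|I_t|\lesssim_p\big(|t|\,\omega(|t|)\big)^{-p}
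\end{equation}
for every $p>0$ and all large $|t|$. Now apply Lemma~\ref{conc}(iii) with $p=1/s$.
\end{proof}

It remains to exclude growth at the threshold mass itself.

\begin{proposition}\label{threshold}
Every $H^\infty_+$ solution with $M(u)=2\pi$ is bounded in each $H^s$, uniformly for $t\in\R$.
\end{proposition}

\begin{proof}
The solution is global by Proposition~\ref{known}(ii). By Lemma~\ref{conc}(ii), it suffices to treat $s=1$. Suppose that $r_n^{-1}:=\|u(t_n)\|_{\dot H^1}\to\infty$, so that $|t_n|\to\infty$. Apply Proposition~\ref{known}(iii) to $r_n^{1/2}u(t_n,r_nx)$. Along a subsequence, we find $x_n$ with $\mu_{t_n}([x_n-1,x_n+1])\to2\pi$.

On the core $\cS(\R)$, we have $A_t/(2t)\to\cL_{u_0}$ as $|t|\to\infty$. Hence for every $\xi\in\R$,
\[
    |\langle e^{-i\xi\cL_{u_0}}u_0,u_0\rangle|=\lim_{n\to\infty}\Big|\int e^{-i\xi x/(2t_n)}\,d\mu_{t_n}(x)\Big|=2\pi=\|u_0\|^2 .
\]
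Therefore $\cL_{u_0}u_0=\lambda u_0$ for some $\lambda\in\R$, which means that $e^{-i\lambda x}u_0$ has zero energy. By Proposition~\ref{known}(iii), $u$ is a Galilean boost of a soliton. Its Sobolev norms are constant, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that a solution as in the theorem exists. Then $m>2\pi$ by Propositions~\ref{known}(ii) and~\ref{threshold}, and \eqref{log} follows from \eqref{logbound}.

Conversely, let $a=\sqrt{m/2\pi}>1$. As observed in \cite{HK}, $\cL_{aQ}$ has a negative eigenvalue. Indeed, $\cL_QQ=0$ gives $\langle\cL_{aQ}Q,Q\rangle=(1-a^2)\|\Pi|Q|^2\|^2<0$. Theorem~\ref{fast} with $w=aQ$ then provides the solution.
\end{proof}

We close with a consequence for finite-time blowup. Here, as in \cite{JK,JKKK}, solutions are not required to lie in the Hardy space.

\begin{corollary}\label{exotic}
Let $m>2\pi$, and let $\omega\geq1$ be nondecreasing and satisfy \eqref{log}. There is a solution $v\in C((-\infty,0);\cS(\R))$ to \eqref{CCM} of mass $m$ such that, for every $s>0$,
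\[
    \lim_{t\nearrow0}\frac{\|v(t)\|_{\dot H^s}}{\omega(1/|t|)}=\infty .
\]
\end{corollary}

\begin{proof}
Let $u$ be given by Theorem~\ref{fast} with $w=\sqrt{m/2\pi}\,Q$. It solves a linear Schr\"odinger equation with Schwartz data and potential $2D\Pi|u|^2\in C(\R;H^\infty_+)$. Weighted energy estimates therefore give $u\in C(\R;\cS)$. By the pseudoconformal symmetry (see \cite{JKKK}),
\[
    v(t,x)=|t|^{-1/2}e^{ix^2/(4t)}u(-1/t,x/|t|)
\]
solves \eqref{CCM} for $t<0$. By \eqref{intervals}, the interval $|t|I_{-1/t}$ carries at least $\pi$ of the mass of $v(t)$. The claim follows from Lemma~\ref{conc}(iii).
\end{proof}

For instance, for any $\gamma<1$, smooth solutions can blow up at time $0$ faster than $\exp(|t|^{-\gamma})$. When $m<4\pi$, the blowup involves a single bubble by \cite{KK}, so the superpolynomial regime of \cite{JKKK} does occur. We do not know whether it occurs in finite time within $H^\infty_+$. If it does, then \eqref{logbound} forces $\log\|u(t)\|_{H^s}$ to be integrable up to the blowup time.

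\end{document}
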